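\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{spherelemma}[theorem]{Sphere Lemma}
\newtheorem{cyclelemma}[theorem]{Cycle Lemma}
\newtheorem{surfacelemma}[theorem]{Surface Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\genus}{genus}

\begin{document}

\title{The Embolic Volume of Exotic Four--Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
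The embolic volume of a closed smooth manifold is the infimum of the volumes of its Riemannian metrics with injectivity radius $\geq 1$. We show that it depends on the smooth structure, and that it is unbounded on the smooth structures of the $K3$ surface. The reason is that in dimension four, with no hypothesis on curvature, volume and injectivity radius bound the genera of a system of surfaces that generates the second homology.
\end{abstract}

\maketitle

\section{Introduction}

A closed Riemannian $n$--manifold $M$ with large injectivity radius has large volume. Berger \cite{Ber1} proved the sharp inequality
\[
\vol M\geq \left(\frac{\inj M}{\pi}\right)^{n}\vol S^{n},
\]
which involves no curvature. Thus the \emph{embolic volume}
\[
\emb M\equiv\inf_{g}\frac{\vol (M,g)}{\inj (M,g)^{n}}
\]
is a positive invariant of the smooth manifold $M$ (see \cite[Chapter 11]{Ber2}).

Much is known about its relation to topology. If it is close to that of $S^n$, then $M$ is homeomorphic to $S^n$ \cite{Cr2}. An upper bound for it bounds the Betti numbers \cite{Gro} and leaves finitely many homotopy types \cite{Yam}. For $n\geq 4$ it leaves finitely many homeomorphism types \cite{GPW}. None of these results tells whether the embolic volume can distinguish homeomorphic manifolds. We show that it can.

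\begin{maintheorem}
For odd $p\geq 3$, let $E(2)_p$ be the elliptic surface obtained from the $K3$ surface by a logarithmic transform of multiplicity $p$. All of these manifolds are homeomorphic to $K3$, and there is a constant $C$ so that
\[
\frac{1}{C}\,\frac{\log p}{(\log\log p)^{4}}\;\leq\;\emb E(2)_p\;\leq\;C\log p .
\]
In particular, the embolic volume is not a homeomorphism invariant, and it is unbounded on a single homeomorphism type.
\end{maintheorem}

The last assertion is special to dimension four, since a closed topological manifold of any other dimension has finitely many smooth structures up to diffeomorphism (see \cite{KS}). We know of no earlier pair of homeomorphic manifolds, in any dimension, whose embolic volumes were shown to differ. For comparison, the systolic volume is a homotopy invariant \cite{Bab}, while the minimal volume, whose definition involves curvature, does depend on the smooth structure \cite{Bes,Kot}.

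The lower bound in the Main Theorem comes from a general estimate. Set
\[
\omega(V)\equiv V\left(\log (2+V)\right)^{4}.
\]

\begin{theorem}\label{genus thm}
There is a universal constant $C$ with the following property. Let $M$ be a closed, oriented Riemannian $4$--manifold with
\[
\inj M\geq 1\quad\text{and}\quad \vol M\leq V.
\]
Then $b_2(M)\leq C\omega(V)$, and $H_2(M;\Z)$ is generated by smoothly embedded, closed, connected, oriented surfaces $\Sigma$ with
\[
\genus\Sigma+|\Sigma\cdot\Sigma|\leq e^{C\omega(V)} .
\]
\end{theorem}

Together with the adjunction inequality, this restricts the Seiberg--Witten basic classes.

\begin{theorem}\label{basic thm}
There is a universal constant $C$ with the following property. Let $M$ be a closed, oriented, smooth $4$--manifold of Seiberg--Witten simple type with $b_2^+>1$. Suppose that two basic classes of $M$ differ by $k\alpha$, where $k\in\Z$ and $\alpha\in H^2(M;\Z)$ is not torsion. Then
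\[
|k|\leq e^{C\omega(\emb M)} .
\]
\end{theorem}

The Main Theorem shows that these bounds must grow at least exponentially, so only the logarithmic factor in $\omega$ can be improved. Theorem \ref{basic thm} applies equally to the knot surgeries of Fintushel and Stern.

\begin{corollary}\label{knot cor}
Let $X$ be a closed, simply connected $4$--manifold of simple type with $b_2^+>1$ and non-zero Seiberg--Witten invariant. Suppose $X$ contains a c-embedded torus with simply connected complement. Then the smooth manifolds homeomorphic to $X$ have arbitrarily large embolic volume.
\end{corollary}

These results bear on the following question, which to our knowledge is open.

\bigskip

\noindent\textbf{Embolic Finiteness Question:} \emph{Given $V>0$, are there only finitely many diffeomorphism types of closed $4$--manifolds with $\emb M\leq V$?}

\bigskip

In dimensions $\geq 5$ the answer is yes \cite{GPW}. In dimension four, finiteness is known in the presence of curvature bounds: two-sided ones in Cheeger's theorem \cite{Che}, and a lower one in a preprint of Pro and Wilhelm \cite{PW}. We do not answer the question in general, because our method bounds the basic classes but not the values of the Seiberg--Witten invariant on them. We do answer it for the following class.

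\begin{corollary}\label{complex cor}
Given $V>0$, there are only finitely many diffeomorphism types of simply connected, compact complex surfaces with $b_2^+>1$ and $\emb M\leq V$.
\end{corollary}

The proof of Theorem \ref{genus thm} adapts an idea that Pro, Sill, and Wilhelm \cite{PSW} used for manifolds of almost maximal volume. They assemble distance functions into a submersion whose fibers have such small dimension that they can be identified, and they read smooth information from the resulting decomposition. Their submersions come from comparison geometry, which is not available here. However, a bound on the injectivity radius is enough to make a \emph{pair} of distance functions,
\[
\Psi=\left(\dist(p,\cdot),\dist(q,\cdot)\right),
\]
a submersion off the geodesic through $p$ and $q$. In dimension four its regular fibers are $2$--spheres, so every surface contained in a fiber is planar.

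We cover $M$ by small balls and represent each homology class by a cycle in the pairwise intersections of their boundaries. These are fibers of maps $\Psi$. The genus of the cycle can then come only from the curves where three boundaries meet, and from the points where four meet. The area formula bounds the number of such points in terms of the volume. There is no bound for the number of curves, but a curve that contains none of the points can be capped off in the fibers and discarded.

\begin{remark}
Several ingredients are borrowed. Covers by balls within the injectivity radius are the standard tool in \cite{Gro,Yam}. Choosing the radii at random from a truncated exponential distribution is a device from the theory of graph decompositions \cite{LS,Bar}. Genus bounds on a generating set of $H_2$ are used to distinguish smooth structures in \cite{AY,Yas}.
\end{remark}

We fix notation in Section 2 and collect the tools we need in Section 3. The theorems and corollaries are proven in Section 4.

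\section{Conventions and Notations}

Manifolds are smooth and connected, and homology and cohomology have integer coefficients. The letter $C$ denotes a positive universal constant that may change from line to line. We write $B(p,r)$ for an open metric ball and $S(p,r)$ for the corresponding metric sphere. If $r<\inj M$, then $B(p,r)$ is contractible and $S(p,r)$ is a smoothly embedded sphere.

Hypersurfaces are in \emph{general position} if, at every point, the normals of those that contain the point are linearly independent. A compact surface is \emph{planar} if each of its components embeds in $S^2$. The first Betti number of a planar surface is at most its number of boundary circles.

For basic classes, simple type, and elliptic surfaces we follow \cite{GS}. In particular, $E(n)_{p,q}$, with $p$ and $q$ relatively prime, is the simply connected, relatively minimal elliptic surface with Euler characteristic $12n$ and multiplicities $p$ and $q$. We write $E(n)_p$ for $E(n)_{p,1}$.

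\section{Basic Tools From Riemannian Geometry and Gauge Theory}

We use two consequences of a lower bound for the injectivity radius. The first is due to Croke.

\begin{theorem}[\cite{Cr1}, Proposition 14]\label{croke}
In a closed Riemannian $4$--manifold, $\vol B(x,r)\geq C^{-1}r^4$ for all $x$ and all $r\leq\frac12\inj M$.
\end{theorem}

The second identifies the fibers of $\Psi$.

\begin{spherelemma}\label{sphere lemma}
Let $M$ be a closed Riemannian $4$--manifold with $\inj M\geq1$. Suppose that $\dist(p,q)$, $r$, and $s$ all lie in $(0,\frac14]$. If $S(p,r)$ and $S(q,s)$ intersect, and do so transversally, then their intersection is diffeomorphic to $S^2$.
\end{spherelemma}

\begin{proof}
Let $\gamma$ be the unit speed geodesic with $\gamma(0)=p$ that extends the segment from $p$ to $q$. The function $h=\dist(q,\cdot)^2$ is smooth on $S(p,r)$. Let $y$ be a critical point of $h|_{S(p,r)}$.

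If $y=q$, then $y=\gamma(r)$. Otherwise the gradients of $\dist(p,\cdot)$ and $\dist(q,\cdot)$ at $y$ agree up to sign. Then a single geodesic through $y$ passes through both $p$ and $q$, at times that differ by at most $\frac34$. Since $\inj M\geq 1$, its portion between $p$ and $q$ is the segment joining them. So $y=\gamma(\pm r)$.

Thus $h|_{S(p,r)}$ has exactly two critical points, its maximum and its minimum. The intersection $F=S(p,r)\cap S(q,s)$ is a regular level, and the gradient flow identifies $F\times\R$ with a twice punctured $3$--sphere. So $F$ is a closed surface homotopy equivalent to $S^2$.
\end{proof}

From gauge theory we need the adjunction inequality.

\begin{theorem}[\cite{KM,MST,OS}; see \cite{GS}, Theorem 2.4.8]\label{adjunction}
Let $M$ be a closed, oriented $4$--manifold of simple type with $b_2^+>1$. Let $\Sigma\subset M$ be an embedded, closed, connected, oriented surface of positive genus whose homology class is not torsion. Then every basic class $\kappa$ satisfies
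\[
|\kappa(\Sigma)|+\Sigma\cdot\Sigma\leq 2\genus\Sigma-2 .
\]
\end{theorem}

The following standard facts can be found in \cite[Sections 2.4, 3.3, 3.4, and 8.3]{GS}.

\begin{proposition}\label{elliptic facts}
\noindent 1. A K\"ahler surface with $b_2^+>1$ has simple type. If its minimal model has canonical class $K$ and its exceptional classes are $e_1,\dots,e_j$, then $\pm K+e_1+\dots+e_j$ are basic classes.

\noindent 2. The diffeomorphism type of $E(n)_{p,q}$ is determined by $n$, $p$, and $q$. Its canonical class is $(npq-p-q)\alpha$ for a non-torsion integral class $\alpha$.

\noindent 3. If $p$ is odd, then $E(2)_p$ is homeomorphic to the $K3$ surface $E(2)$.

\noindent 4. Let $X_0$ be the complement in $E(2)$ of an open tubular neighborhood of a regular fiber. Let $\mu\in H_1(\partial X_0)$ be the meridian, and let $\beta$ be a primitive class in the fiber direction. If $T^2\times D^2$ is glued to $X_0$ so that $\partial D^2$ represents $\beta+p\mu$, then the result is diffeomorphic to $E(2)_p$.
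\end{proposition}

\begin{theorem}[\cite{FS}]\label{knot surgery}
Let $X$ be a closed, simply connected $4$--manifold with $b_2^+>1$. Let $T\subset X$ be a c-embedded torus, that is, a homologically essential torus of square zero that is a regular fiber in a cusp neighborhood. Suppose $X\setminus T$ is simply connected. Then for each knot $J$, the knot surgery $X_J$ is homeomorphic to $X$, and
\[
SW_{X_J}=SW_X\cdot\Delta_J\left(\exp 2[T]\right),
\]
where $\Delta_J$ is the symmetrized Alexander polynomial.
\end{theorem}

The upper bound in the Main Theorem uses one fact from group theory.

\begin{theorem}[\cite{LMR}]\label{distortion}
Fix a finite generating set of $SL(3,\Z)$ and a unipotent element $U$. For $p\geq 2$, the word length of $U^p$ is at most a constant times $\log p$.
\end{theorem}

\section{Genus Bounds}

We first explain how Theorem \ref{genus thm} gives the other results in the introduction. The rest of the section proves Theorem \ref{genus thm}.

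\begin{proof}[Proof of Theorem \ref{basic thm} assuming Theorem \ref{genus thm}]
Given $V>\emb M$, choose a metric with $\inj M\geq 1$ and $\vol M\leq V$. Let $\kappa-\kappa'=k\alpha$, where $\kappa$ and $\kappa'$ are basic classes. Since $\alpha$ is not torsion, one of the generators $\Sigma$ from Theorem \ref{genus thm} has $\alpha(\Sigma)\neq0$. Add a trivial handle to $\Sigma$, so that its genus is positive. By Theorem \ref{adjunction},
\[
|k|\leq|\kappa(\Sigma)|+|\kappa'(\Sigma)|\leq 4\genus\Sigma+2|\Sigma\cdot\Sigma|\leq e^{C\omega(V)} .
\]
Now let $V$ decrease to $\emb M$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Proposition \ref{elliptic facts}, $E(2)_p$ is homeomorphic to $K3$ and has the basic classes $\pm(p-1)\alpha$. So $V=\emb E(2)_p$ satisfies
\[
\log p\leq C\,V\left(\log(2+V)\right)^4 .
\]
If $V\leq\log p$, then $\log(2+V)\leq C\log\log p$, and the lower bound follows. If $V>\log p$, it is immediate.

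For the upper bound, identify $\partial X_0$ with $T^3=\R^3/\Z^3$ so that $\beta$ and $\mu$ are the first two basis vectors, and let $g_0$ be the standard flat metric. Identify $\partial(T^2\times D^2)$ with $T^3$ so that $\partial D^2$ represents $\beta$. Let $U$ be the elementary matrix with $U\beta=\beta+\mu$. By Part 4 of Proposition \ref{elliptic facts}, gluing by $U^p$ gives $E(2)_p$.

Fix metrics on $X_0$ and on $T^2\times D^2$ that are products near the boundary and induce $g_0$ on it. For each $s$ in a finite symmetric generating set of $SL(3,\Z)$, fix a metric on $T^3\times[0,1]$ that is a product near the boundary and induces $g_0$ at one end and $s^*g_0$ at the other. By Theorem \ref{distortion}, $U^p=s_\ell\cdots s_1$ with $\ell\leq C\log p$. Insert the corresponding $\ell$ cylinders between $T^2\times D^2$ and $X_0$, gluing the far end of the $i$th cylinder to the next piece by $s_i$.

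This gives a metric on $E(2)_p$ of volume at most $C(\ell+1)$. Every ball of some fixed radius lies in a union of two adjacent pieces, and these unions belong to finitely many isometry types. So the injectivity radius is bounded below independently of $p$, and $\emb E(2)_p\leq C\log p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{knot cor}]
Every basic class of $X$ vanishes on $T$ by Theorem \ref{adjunction}. So by Theorem \ref{knot surgery}, $X_J$ has simple type. Fix a basic class $\kappa$ of $X$. The terms of $SW_X$ that belong to the classes $\kappa+2j[T]$ form a non-zero Laurent polynomial in $\exp 2[T]$. Its product with $\Delta_J$ has span at least that of $\Delta_J$. So $X_J$ has two basic classes that differ by $k[T]$, where $k$ is at least twice the span of $\Delta_J$. This span can be arbitrarily large, and Theorem \ref{basic thm} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{complex cor}]
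By the classification of surfaces \cite{BHPV}, such a surface is K\"ahler. Its minimal model is either of general type or diffeomorphic to some $E(n)_{p,q}$ with $n\geq2$. Theorem \ref{genus thm} bounds $b_2$. Hence it bounds the number of blow-ups and the Chern numbers of the minimal model.

Minimal surfaces of general type with given Chern numbers have finitely many diffeomorphism types \cite{Gie}. In the elliptic case, $n$ is bounded. Moreover, Proposition \ref{elliptic facts} and Theorem \ref{basic thm} bound $npq-p-q$, which is at least $pq-1$. So $p$ and $q$ are bounded too.
\end{proof}

\subsection{The Sphere Arrangement}

From now on, $M$ is as in Theorem \ref{genus thm}. Theorem \ref{croke} gives $V\geq C^{-1}$, which we use without comment to absorb constants.

Set $\rho=\frac1{100}$, and let $p_1,\dots,p_m$ be a maximal set of points with pairwise distances $\geq\rho$. The balls $B(p_a,\rho)$ cover $M$, and the balls $B(p_a,\frac\rho2)$ are disjoint. So by Theorem \ref{croke},
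\[
m\leq CV .
\]
Given radii $r_1,\dots,r_m\in(\rho,2\rho)$, set
\[
d_a\equiv\dist(p_a,\cdot),\qquad u_a\equiv d_a-r_a,\qquad S_a\equiv S(p_a,r_a).
\]
For $I\subset\{1,\dots,m\}$, write $d_I=(d_a)_{a\in I}$, $u_I=(u_a)_{a\in I}$, and $S_I=\bigcap_{a\in I}S_a$. By Sard's Theorem, the $S_a$ are in general position for almost every choice of radii. In that case $S_I$ is a closed submanifold of codimension $|I|$. By the Sphere Lemma,
\[
F_{ab}\equiv S_a\cap S_b,\qquad a<b,
\]
is either empty or a $2$--sphere. We orient each $F_{ab}$ arbitrarily.

\begin{definition}
A \emph{vertex} is a point of some $S_I$ with $|I|=4$. It is \emph{exposed} if it lies in none of the balls $B(p_j,r_j)$ with $j<\max I$. We let $N$ be the number of vertices and $N_0$ the number of exposed vertices.
\end{definition}

The genus of our surfaces will be linear in $N$ but exponential in $N_0$. So we need a good estimate for $N_0$ and only a rough one for $N$.

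\begin{proposition}\label{radii}
The radii can be chosen so that the $S_a$ are in general position,
\[
N_0\leq C\omega(V),\quad\text{and}\quad N\leq CV^4\omega(V).
\]
\end{proposition}

\begin{proof}
Set $\lambda=\rho^{-1}\log(m+1)$. Choose the radii independently at random, so that the probability of $r_a>t$ is
\[
G(t)=\frac{(m+1)e^{-\lambda(t-\rho)}-1}{m}\quad\text{for }t\in[\rho,2\rho].
\]
Thus $G=1$ below $\rho$ and $G=0$ above $2\rho$. The density $\phi=-G'$ of $r_a$ vanishes outside $[\rho,2\rho]$ and satisfies
\begin{equation}\label{hazard}
\phi\leq\lambda\left(G+\tfrac1m\right)\leq2\lambda .
\end{equation}

Fix $I$ with $|I|=4$, and let $I'$ be the set of indices $j\notin I$ with $j<\max I$. The exposed vertices in $S_I$ are the points $x$ with $d_a(x)=r_a$ for $a\in I$ and $d_j(x)\geq r_j$ for $j\in I'$. The map $d_I$ is smooth where $\rho<d_a<2\rho$ for all $a\in I$, and its Jacobian is at most $1$ in absolute value. Average first over the radii indexed by $I'$, and then apply the area formula to $d_I$. This shows that the expected number of exposed vertices in $S_I$ is at most
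\begin{equation}\label{area}
\int_M\ \prod_{a\in I}\phi(d_a(x))\prod_{j\in I'}\left(1-G(d_j(x))\right)\,dx .
\end{equation}

For fixed $x$, set
\[
q_a=\frac{G(d_a(x))+\frac1m}{1+\frac1m}\in[0,1],\quad\text{so that}\quad 1-q_a=\frac{1-G(d_a(x))}{1+\frac1m}.
\]
By (\ref{hazard}), the sum over $I$ of the integrands in (\ref{area}) is at most
\[
\lambda^4\left(1+\tfrac1m\right)^m\ \sum_{I}\ \prod_{a\in I}q_a\prod_{j\in I'}(1-q_j).
\]
Consider independent events with probabilities $q_1,\dots,q_m$. The term indexed by $I$ is the probability that the first four events to occur are those in $I$. So the sum is at most $1$, and the expectation of $N_0$ is at most $3\lambda^4V$.

Omitting the second product from (\ref{area}), we see that the expectation of $N$ is at most $m^4(2\lambda)^4V$. By Markov's inequality, with positive probability neither $N_0$ nor $N$ exceeds three times its bound. Since $m\leq CV$ and $\lambda\leq C\log(2+V)$, the result follows.
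\end{proof}

We fix such radii for the rest of the paper.

\subsection{The Cycle Decomposition}

Let $\Gamma$ be the union of those components of the curves $S_I$, $|I|=3$, that contain a vertex. It is a graph with $N$ vertices of valence $8$, and hence with $4N$ edges. A \emph{face} is a component of some $F_{ab}\setminus\Gamma$, with the orientation of $F_{ab}$.

\begin{definition}
A \emph{face cycle of weight $\leq W$} is a $2$--cycle $\sum_f w_f[f]$, where $f$ runs over the faces and the $w_f$ are integers with $|w_f|\leq W$.
\end{definition}

Theorem \ref{genus thm} follows from the next two lemmas.

\begin{cyclelemma}\label{cycle lemma}
The group $H_2(M)$ has rank at most $12N_0$, and it is generated by face cycles of weight $\leq e^{CN_0}$.
\end{cyclelemma}

\begin{surfacelemma}\label{surface lemma}
A face cycle of weight $\leq W$ is homologous in $M$ to a smoothly embedded, closed, connected, oriented surface $\Sigma$ with
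\[
\genus\Sigma+|\Sigma\cdot\Sigma|\leq CNW^2 .
\]
\end{surfacelemma}

\begin{proof}[Proof of Theorem \ref{genus thm} assuming the cycle and surface lemmas]
By Proposition \ref{radii}, $b_2(M)\leq12N_0\leq C\omega(V)$. The two lemmas give generators $\Sigma$ of $H_2(M)$ with
\[
\genus\Sigma+|\Sigma\cdot\Sigma|\leq CNe^{CN_0}\leq CV^4\omega(V)e^{C\omega(V)}\leq e^{C\omega(V)} .\qedhere
\]
\end{proof}

To prepare for the Cycle Lemma, we partition $M$ by giving each point to the first ball that contains it. The closed sets
\[
R_a\equiv\left\{u_a\leq0,\ \text{and}\ u_j\geq0\ \text{for all}\ j<a\right\}
\]
cover $M$. For $x\in M$, let $k(x)$ be the least index with $u_{k(x)}(x)<0$, and set
\[
I(x)\equiv\left\{a<k(x)\mid u_a(x)=0\right\}.
\]
Then $x\in R_a$ if and only if $a\in I(x)$ or $a=k(x)$. So the sets
\[
P_j\equiv\left\{x\mid |I(x)|\geq4-j\right\},\qquad j=0,1,2,
\]
are closed. Indeed, $P_j$ is the set of points that lie in at least $5-j$ of the $R_a$. Note that $P_0$ is the set of exposed vertices. Triangulate $M$ so that every $S_a$ is a subcomplex. Since $I(x)$ depends only on the signs of the $u_a(x)$, each $P_j$ is a subcomplex of dimension at most $j$.

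If $y$ is close to $x$, then $I(y)\subset I(x)$, with equality exactly when $y\in S_{I(x)}$. Therefore,
\begin{equation}\label{local}
\text{near a point $x$ with $|I(x)|=4-j$, the set $P_j$ coincides with $S_{I(x)}$.}
\end{equation}
In particular, $P_1\setminus P_0$ is a $1$--manifold, and $I(x)$ is constant on each of its components. We call its compact components \emph{circles} and the others \emph{arcs}. The arcs end at exposed vertices, so they lie in $\Gamma$. At most eight ends meet at each vertex, so the number $A$ of arcs satisfies
\begin{equation}\label{arcs}
A\leq4N_0 .
\end{equation}
We have no bound for the number of circles.

\begin{proposition}\label{onto}
The map $H_2(P_2)\longrightarrow H_2(M)$ is onto.
\end{proposition}

\begin{proof}
By Poincar\'e--Lefschetz duality, this map is identified with $H^2(M,M\setminus P_2)\longrightarrow H^2(M)$. So it suffices to show that every complex line bundle $\xi$ over $M$ is trivial over $M\setminus P_2$.

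No point of $M\setminus P_2$ lies in three of the $R_a$. Enlarge the sets $R_a\setminus P_2$ to open subsets $U_a$ of $M\setminus P_2$ that have the same property and satisfy $U_a\subset B(p_a,3\rho)$. Let $\{\chi_a\}$ be a partition of unity on $M\setminus P_2$ subordinate to $\{U_a\}$. Choose a unit section $\sigma_a$ of $\xi$ over each contractible ball $B(p_a,\frac12)$.

If $a<b$ and $U_a\cap U_b\neq\emptyset$, then both $\sigma_a$ and $\sigma_b$ are defined on the contractible ball $B(p_a,3\rho)$. So $\sigma_b=e^{i\theta_{ab}}\sigma_a$ there for some continuous real function $\theta_{ab}$. Set $\theta_{ba}=-\theta_{ab}$ and $\theta_{aa}=0$. On $U_a$, consider the section
\[
\exp\Big(i\sum_b\chi_b\theta_{ab}\Big)\sigma_a .
\]
On $U_a\cap U_b$ we have $\chi_a+\chi_b=1$, so these sections agree on overlaps. They trivialize $\xi$ over $M\setminus P_2$.
\end{proof}

We can now prove the two lemmas.

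\begin{proof}[Proof of the Cycle Lemma]
Each arc lies in exactly three of the spheres $F_{ab}$. Let $\Lambda$ be the group of families $(\gamma_{ab})$ such that
\begin{itemize}
\item $\gamma_{ab}$ is a $1$--cycle that is an integral combination of arcs lying in $F_{ab}$, and
\item $\sum_{a<b}\gamma_{ab}=0$.
\end{itemize}
By the Sphere Lemma, $\gamma_{ab}$ bounds a $2$--chain $z_{ab}$ in $F_{ab}$, which is unique up to a multiple of $[F_{ab}]$. Moreover, $[F_{ab}]$ is null homologous in $M$, because it lies in a contractible ball. So
\[
\Theta:\Lambda\longrightarrow H_2(M),\qquad\Theta\left((\gamma_{ab})\right)=\Big[\sum_{a<b}z_{ab}\Big],
\]
is a well-defined homomorphism.

We claim that $\Theta$ is onto. By Proposition \ref{onto}, any class is represented by a simplicial $2$--cycle $z$ in $P_2$. Each $2$--simplex of $P_2$ lies in exactly one $F_{ab}$, so $z=\sum z_{ab}$ with $z_{ab}$ a chain in $F_{ab}$. By (\ref{local}), at most one of the $z_{ab}$ is non-zero near a point of $P_2\setminus P_1$. Since $\partial z=0$, each $\partial z_{ab}$ is supported in $P_1$. As it is a cycle, it is an integral combination of the arcs and circles that lie in $F_{ab}$.

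Let $O\subset S_a\cap S_b\cap S_c$ be one of the circles, with $a<b<c$, and orient it. Let $k_{ab}$, $k_{ac}$, and $k_{bc}$ be its coefficients in $\partial z_{ab}$, $\partial z_{ac}$, and $\partial z_{bc}$. They sum to zero. By the Sphere Lemma, $O$ bounds disks $D_{ab}\subset F_{ab}$, $D_{ac}\subset F_{ac}$, and $D_{bc}\subset F_{bc}$. Then
\[
k_{ab}D_{ab}+k_{ac}D_{ac}+k_{bc}D_{bc}
\]
is a $2$--cycle in the contractible ball $B(p_a,7\rho)$, so it is null homologous. Subtracting its three terms from $z_{ab}$, $z_{ac}$, and $z_{bc}$ removes $O$ from their boundaries. It changes neither the other coefficients of these boundaries nor the class of $z$ in $M$. After doing this for every circle, we have $(\partial z_{ab})\in\Lambda$. This proves the claim.

Next we find small generators of $\Lambda$. An element of $\Lambda$ has three integer coordinates for each arc, so $\Lambda\subset\Z^{3A}$. In particular, $b_2(M)\leq3A\leq12N_0$.

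The equations that define $\Lambda$ are of two kinds. For each arc, its three coordinates sum to zero. For each exposed vertex and each $F_{ab}$ containing it, the boundary of $\gamma_{ab}$ vanishes at that vertex, where at most four ends of arcs in $F_{ab}$ meet. So $\Lambda$ is the kernel of an integer matrix whose rows have Euclidean length at most $2$. By Hadamard's inequality, all minors of this matrix are at most $2^{3A}$ in absolute value. By Cramer's rule, $\Lambda\otimes\mathbb Q$ has a basis of integer vectors whose coordinates obey the same bound. These vectors, together with the points of $\Lambda$ in the parallelepiped they span, generate $\Lambda$. Thus $\Lambda$ is generated by elements with coordinates at most $3A\cdot2^{3A}$ in absolute value.

Let $(\gamma_{ab})$ be such an element. The closures of the arcs in $F_{ab}$ divide it into regions, and $z_{ab}$ has a constant coefficient on each region. We may take this coefficient to be $0$ on one region. It changes across an arc by the corresponding coefficient of $\gamma_{ab}$, and every region can be reached by crossing at most $A$ arcs. So all coefficients of $z_{ab}$ are at most $3A^2\,2^{3A}$ in absolute value. Since the arcs lie in $\Gamma$, the sum $\sum z_{ab}$ is a face cycle. By (\ref{arcs}), its weight is at most $e^{CN_0}$.
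\end{proof}

\begin{proof}[Proof of the Surface Lemma]
Let $z=\sum w_f[f]$ be the given cycle. We construct $\Sigma$ first away from $\Gamma$, then along its edges, and finally near its vertices.

Since the $S_a$ are in general position, there is an $\eta>0$ so that each $u_I$ is a submersion at all points where $|u_a|\leq2\eta$ for every $a\in I$. If $\eta$ is small enough, Ehresmann's Theorem, applied to manifolds with corners, gives the following.
\begin{itemize}
\item A vertex $v\in S_I$ has a neighborhood $Q_v$ that $u_I$ maps diffeomorphically onto $[-\eta,\eta]^4$. These cubes are disjoint. They contain in their interiors all points at which four of the $|u_a|$ are less than $\eta$.
\item For an edge $e\subset S_I$ of $\Gamma$, let $T_e$ be the component of
\[
\left\{|u_a|\leq\eta\ \text{for}\ a\in I,\quad|u_j|\geq\eta\ \text{for}\ j\notin I\right\}
\]
that meets $e$. Then $T_e\cong[0,1]\times[-\eta,\eta]^3$, where the projection to the second factor is $u_I$. The two ends of $T_e$ are facets of cubes, and each facet occurs exactly once as such an end.
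\item Let $H$ be the union of the cubes $Q_v$ and the tubes $T_e$. As $(s,t)$ varies in $(-\eta,\eta)^2$, the surface $\{u_a=s,\ u_b=t\}\setminus\mathrm{int}\,H$ moves by an isotopy that keeps its boundary in $\partial H$.
\end{itemize}
Thus a face $f\subset F_{ab}$ has a compact parallel copy $f(s,t)$ for every pair of \emph{offsets} $(s,t)$. By the Sphere Lemma, $f(s,t)$ is planar.

For each face $f$, take $|w_f|$ of these copies, oriented by the sign of $w_f$. Call them \emph{sheets}, and choose them so that all of the offsets used are distinct. Two sheets whose index pairs share an index $a$ are disjoint, because $u_a$ takes different constant values on them. Two sheets with four distinct indices could meet only in the interior of a cube, so they too are disjoint. Let $\Sigma_{\mathrm{out}}$ be the union of the sheets.

The sheets meet a tube $T_e$ in a set $[0,1]\times Y$, where $Y\subset\partial[-\eta,\eta]^3$ consists of at most $6W$ signed points. The sum of the signs is, up to sign, the coefficient of $e$ in $\partial z$, so it is zero. Join the points of $Y$ in pairs of opposite sign. For each pair, use a path made of two straight segments with a generic break point inside $[-\eta,\eta]^3$. These paths are disjoint. Their products with $[0,1]$ are \emph{strips} that extend $\Sigma_{\mathrm{out}}$ across $T_e$ as an oriented surface. There are at most $4N\cdot3W=12NW$ strips in all.

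The surface obtained so far meets $\partial Q_v$ in an oriented polygonal link $L_v$. It has at most $3W$ paths in each of the eight facets, and hence at most $\nu=48W$ segments. Project $\partial Q_v$ radially to the unit $3$--sphere, and then project from a generic pair of antipodal points to the equatorial $2$--sphere. Segments go to arcs of great circles, and two of these cross at most twice. So $L_v$ has a diagram with at most $\nu^2$ crossings. By Seifert's algorithm, it bounds an oriented surface whose first Betti number is at most $\nu^2$. Push the interior of this surface into $Q_v$.

Let $\Sigma_{\mathrm{in}}$ be the union of these Seifert surfaces and the strips. After rounding corners, $\Sigma=\Sigma_{\mathrm{out}}\cup\Sigma_{\mathrm{in}}$ is a smoothly embedded, closed, oriented surface.

Shrinking the offsets to zero shows that $\Sigma$ and $z$ have the same class in $H_2(M,H)$. Since $H$ deformation retracts to the graph $\Gamma$, the map $H_2(M)\longrightarrow H_2(M,H)$ is injective. So $\Sigma$ is homologous to $z$.

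To estimate the genus, let $k$ be the number of boundary circles of $\Sigma_{\mathrm{out}}$. Each contains a long side of a strip, so $k\leq24NW$. Since $\Sigma_{\mathrm{out}}$ is planar, $b_1(\Sigma_{\mathrm{out}})\leq k$. Also, $b_1(\Sigma_{\mathrm{in}})\leq N\nu^2+12NW$. The Mayer--Vietoris sequence gives
\[
b_1(\Sigma)\leq b_1(\Sigma_{\mathrm{out}})+b_1(\Sigma_{\mathrm{in}})+k\leq CNW^2 .
\]

To estimate the self-intersection, construct a second surface $\Sigma'$ from $z$, using new offsets and new generic break points. It is disjoint from $\Sigma$ outside the cubes. So $\Sigma\cdot\Sigma=\Sigma\cdot\Sigma'$ is the sum over $v$ of the linking numbers of $L_v$ with the corresponding link $L_v'$. In a projection as above, these two links cross at most $2\nu^2$ times. Therefore $|\Sigma\cdot\Sigma|\leq CNW^2$.

Finally, join the components of $\Sigma$ by thin tubes along a tree. This changes neither its homology class nor its total genus. If $\Sigma$ is empty, replace it with a small $2$--sphere.
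\end{proof}

Theorem \ref{genus thm} is now proven, and with it Theorem \ref{basic thm}, Corollaries \ref{knot cor} and \ref{complex cor}, and the Main Theorem.

\end{document}
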